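\documentclass{article}
\usepackage{a4,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ten}{\mathsf T}
\newcommand{\sm}{\smallsetminus}
\newcommand{\et}{\mathit{et}}
\newcommand{\nr}{\mathit{nr}}
\newcommand{\el}{\mathit{el}}
\newcommand{\Cl}{\mathit{Cl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\lang}{\longrightarrow}
\newcommand{\ressum}{\mathop{{\bigoplus}'}\limits}
\newcommand{\freeprod}{\mathop{\mbox{\LARGE$\ast$}}\limits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
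\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}

\title{\bf\boldmath On pro-$p$ coverings of arithmetic curves\\
with prescribed local extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a global field and $p\neq\mathrm{char}(k)$ a prime number. For odd $p$,
A.~Schmidt showed that a marked arithmetic curve becomes a $K(\pi,1)$ for $p$ when a
suitable finite set $S_0$ of primes is removed. His theorem allows unlimited
ramification at $S_0$. We show that local degree $p^2$ is enough. For a suitable
$S_0$, his assertions on local extensions, free products and cohomology hold for the
maximal $p$-extension with arbitrarily prescribed completions at the ramified places,
provided that those at $S_0$ are not procyclic. The proviso cannot be weakened to
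``ramified''. The prime $p=2$ is included, also for fields with real places. As an
application, almost all abelian $p$-extensions of a number field need no auxiliary
primes at all.
\end{abstract}

\section{Introduction}

Fix a global field $k$, a prime number $p\neq \mathrm{char}(k)$ and disjoint finite
sets of places $S$ and $T$. As usual, $k_S^T(p)$ is the largest $p$-extension of $k$
in which only places of $S$ ramify and all places of $T$ split completely, and
$G_S^T(k)(p)$ is its Galois group. Our sets may contain archimedean places, and a real
place is unramified if it stays real. In $k_S^T(p)$ nothing is required at the places
of $S$. More generally, we may choose a family $\Omega=(\Omega_\p)_{\p\in S}$ of finite
or infinite Galois $p$-extensions $\Omega_\p|k_\p$ and consider the largest
subextension
\[
k_\Omega^T\subset k_S^T(p)
\]
whose completions above each $\p\in S$ lie in $\Omega_\p$.

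Building on Labute's mild pro-$p$-groups \cite{La}, Schmidt proved for odd $p$ that
one can add a finite set $S_0$ to $S$ so that $G_{S\cup S_0}^T(k)(p)$ has
cohomological dimension~$2$, has full decomposition groups, and computes the \'etale
cohomology of the corresponding marked curve (\cite{Sch}, Theorem~1.1). Labute and
Min\'a\v{c} \cite{LM} extended this to $p=2$ for fields without real places, and
obtained mild groups over $\Q$ for $p=2$; see also Forr\'e \cite{Fo}. Feuerpfeil, Hamza
and Lim \cite{FHL} recently showed that, over $\Q$ and for odd $p$, two additional
primes give cohomological dimension~$2$ if $S$ consists of at least two tame primes,
with an analogue for number fields under further hypotheses. In all these results the
ramification at the added primes is unrestricted. Fields of the form $k_\Omega^T$ with
bounded ramification were studied by Hajir, Maire and Ramakrishna \cite{HM,HMR1}, who
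prove their infinitude by the Golod--Shafarevich inequality. Their Galois groups have
torsion in general, so they are not mild.

We show that Schmidt's theorem holds for these fields too, and that the auxiliary
primes may even have finite local degree. Call a non-archimedean place $\q$
\emph{tame} if its norm $|\q|$ is congruent to $1$ modulo $p$. Let $X$ be the complete
arithmetic curve with function field $k$. The notation $(X\sm S,T)_K$ for marked curves
is recalled in section~\ref{normsec}.

\begin{theorem}\label{main}
Let $k$ be a global field and $p\neq\mathrm{char}(k)$ any prime number. Suppose given
finite sets of places $S$ and $T$ and a set $\M$ of Dirichlet density zero, pairwise
disjoint. Then there is a finite set $S_0$ of tame primes outside $S\cup T\cup\M$ with
the following property. For every family $\Omega=(\Omega_\p)_{\p\in S\cup S_0}$ of
Galois $p$-extensions such that
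\[
\Omega_\p|k_\p \text{ is not procyclic for } \p\in S_0,
\]
the assertions below hold.
\begin{itemize}
\item[\rm(i)] If all $\Omega_\p|k_\p$ are finite, then $G(k_\Omega^T|k)$ has virtual
cohomological dimension $3$ if $\mu_p\subset k$, and $2$ otherwise. If
$\Omega_\p=k_\p(p)$ for all $\p$, then $H^2(G(k_\Omega^T|k),\F_p)$ is spanned by
cup-products of classes of degree one, and the group has cohomological dimension~$2$
unless $p=2$ and $S$ contains a real place.
\item[\rm(ii)] $(k_\Omega^T)_\p=\Omega_\p$ for all $\p\in S\cup S_0$.
\item[\rm(iii)] The local groups at all places of $S\cup S_0$ form a free
pro-$p$-product:
\[
\freeprod_{\p\in (S\cup S_0)(k_\Omega^T)} G(k_\p(p)|\Omega_\p)
\stackrel{\sim}{\lang} G\big(k_{S\cup S_0}^T(p)|k_\Omega^T\big).
\]
\item[\rm(iv)] Let $S',T'\subset S\cup S_0$ be disjoint, with $\Omega_\p=k_\p(p)$ for
$\p\in S'$ and $\Omega_\p\supset k_\p^\nr(p)$ for $\p\in(S\cup S_0)\sm(S'\cup T')$; for
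instance $S'=\varnothing$, $T'=S\cup S_0$. Then
\[
H^i_\et\big((X\sm S',T\cup T')_{k_\Omega^T},\F_p\big)=0\quad\text{for all } i\geq 1.
\]
\end{itemize}
\end{theorem}

\begin{remarks}
1. Taking $\Omega_\p=k_\p(p)$ everywhere and $S'=S\cup S_0$ gives assertions (i), (ii)
and (iv) of Schmidt's theorem (for the last one see \cite{Sch}, Lemma~2.2). His
assertion (iii) is the case where $\Omega_\p=k_\p$ on $S$ and $\Omega_\p=k_\p(p)$ on
$S_0$. In particular, his theorem holds for $p=2$ over every number field, the real
places being kept unramified.

2. Apart from the prime $2$, the new point is the freedom at $S_0$; conditions at $S$
alone could be deduced from Schmidt's free product decomposition. The smallest
permitted choice at $\p\in S_0$ is the extension with group $(\Z/p\Z)^2$. If all
$\Omega_\p$ are finite, (ii) and (iv) produce a finite $p$-extension of $k$ whose
\emph{complete} curve is a $K(\pi,1)$ for $p$, even with all ramified places marked.

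3. The theorem becomes false if ``not procyclic'' is replaced by ``ramified'', see
Example~\ref{sharp}. We do not decide whether specially chosen local extensions of
degree $p$ can suffice. We also make no attempt to keep $S_0$ small, and we say nothing
about the full profinite group $G_S^T(k)$.
\end{remarks}

Bounded ramification can be absorbed by a finite extension of the base field. This
leads to a version of Schmidt's assertions (ii)--(iv) with $S_0=\varnothing$.

\begin{theorem}\label{almostall}
Let $k$ be a number field, $p$ a prime number, $\Gamma\neq 1$ a finite abelian
$p$-group and $S$, $T$ disjoint finite sets of places of $k$. Order the extensions
$K|k$ with group $\Gamma$ by the norm of the conductor. Then the following hold for a
set of $K$ of density one.
\begin{itemize}
\item[\rm(i)] $K_S^T(p)_\p=K_\p(p)$ for all $\p\in S(K)$.
\item[\rm(ii)] $G(K_S^T(p)|K_\varnothing^{S\cup T}(p))$ is the free pro-$p$-product of
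the groups $G(K_\p(p)|K_\p)$, $\p\in S(K_\varnothing^{S\cup T}(p))$.
\item[\rm(iii)] $(X\sm S,T)_K$ has the $K(\pi,1)$-property for $p$.
\item[\rm(iv)] $G_\varnothing^T(K)(p)$ has cohomological dimension $3$ if
$\mu_p\subset k$, and $2$ otherwise.
\end{itemize}
\end{theorem}

For $T=\varnothing$, (iv) concerns the $p$-class field tower. The problem of its
cohomological dimension is discussed in \cite{HMR2}. Vogel \cite{Vo} obtained
dimension~$2$, with the help of a computer, for a finite list of imaginary quadratic
fields and odd $p$.

The proof of Theorem~\ref{main} compares Hilbert series, as in the work of
Golod--Shafarevich, Anick \cite{An} and Labute. The local relations bound the graded
group algebra from above by an explicit algebra, which we build by amalgamation. The
Greenberg--Wiles formula bounds it from below. The two bounds agree, and this forces a
sequence of dual Selmer groups to vanish. From \cite{Sch} we take the idea of first
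enlarging $T$, the passage from cohomology to free products, and the link with
universal norms. The topological model is Dehn filling; compare (iii) with the free
product decomposition of filling kernels in \cite{DGO}.

\section{Marked curves and universal norms}\label{normsec}

Cohomology without indicated coefficients has coefficients $\F_p$. We put $\delta=1$
if $\mu_p\subset k$ and $\delta=0$ if not. The superscript $\el$ indicates a maximal
elementary abelian $p$-extension, and ${}^\vee$ is the Pontryagin dual. For archimedean
$\p$ we put $k_\p^\nr(p)=k_\p$. For an infinite extension $K|k$, a sum $\bigoplus'$
over places of $K$ is the direct limit of the corresponding sums over the finite
subextensions. Free products over profinite sets of places are formed as in
\cite{NSW}, Chapter~IV.

We use the \'etale site of the marked curve $(X\sm S,T)$ from \cite{Sch}, \S2. Its
finite coverings are the \'etale coverings of $X\sm S$ in which $T$ splits completely.
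The subscript $K$ denotes normalization in $K$. To allow real places when $p=2$, we
include the archimedean places in $X$ in the manner of Artin and Verdier (see
\cite{Zi}). The local cohomology at such a place is then the same as at a marked
point: it is $H^{i-1}(k_\p)$ in degree $i\geq2$ and zero in lower degrees. This changes
nothing if $p$ is odd or $k$ has no real place. The $K(\pi,1)$-property for $p$ means
that the universal pro-$p$-covering has no cohomology in positive degrees.

Let $\Sigma$ be a finite nonempty set of places containing the set $S_p\cup S_\infty$
of places above $p$ and infinity. Let $S,T\subset\Sigma$ be disjoint and
$K\subset k_\Sigma(p)$. Excision and \cite{Sch}, Propositions~3.1 and~3.2, give the
long exact sequence
\begin{multline}\label{exc}
0\to H^1_\et((X\sm S,T)_K)\to H^1(G_\Sigma(K))\to
\ressum_{\p\in(\Sigma\sm S)(K)}H^1_*(K_\p)\\
\to H^2_\et((X\sm S,T)_K)\to H^2(G_\Sigma(K))\to\cdots,
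\end{multline}
where $H^i_*=H^i$ above $T\cup S_\infty$ and $H^i_*=H^i/H^i_\nr$ elsewhere. For finite
$K|k$ we also have the Poitou--Tate sequence (\cite{NSW}, 8.6.10)
\begin{multline}\label{PT}
H^1(G_\Sigma(K))\to\bigoplus_{\Sigma(K)}H^1(K_\p)\to H^1(G_\Sigma(K),\mu_p)^\vee\\
\to H^2(G_\Sigma(K))\to\bigoplus_{\Sigma(K)}H^2(K_\p)\to\mu_p(K)^\vee\to0,
\end{multline}
and $H^i(G_\Sigma(K))\cong\bigoplus_{\Sigma(K)}H^i(K_\p)$ for $i\geq3$. Suppose that $p$
is odd or that $S$ has no real place. Then these sequences show, for finite $K|k$, that
\begin{equation}\label{top}
\dim H^i_\et((X\sm S,T)_K)=
\begin{cases}
\delta&\text{if } i=3 \text{ and } S\subset S_\infty,\\
0&\text{in all other cases with } i\geq3.
\end{cases}
\end{equation}

\begin{definition}
For a Galois subextension $L|k$ of $k_\Sigma(p)|k$ put
\[
\V_\Sigma(L)=\varprojlim_{K\subset L}H^1(G_\Sigma(K),\mu_p),
\]
where $K|k$ is finite and the transition maps are the norms.
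\end{definition}

By Kummer theory, $H^1(G_\Sigma(K),\mu_p)$ consists of the classes in $K^\times/p$ whose
valuations outside $\Sigma$ are divisible by $p$. By Shapiro's lemma,
\[
\V_\Sigma(L)=H^1\big(G_\Sigma(k),\F_p[[G(L|k)]]\otimes\mu_p\big).
\]
Here the cohomology of a compact module is the projective limit over its finite
quotients. All groups in this limit are finite, so long exact sequences are available.
The next two statements are in the spirit of \cite{Sch}, Propositions~7.1 and~9.2.

\begin{lemma}\label{mono}
{\rm(a)} If $L\subset L'\subset k_\Sigma(p)$ are Galois over $k$ and $\V_\Sigma(L)=0$,
then $\V_\Sigma(L')=0$.

{\rm(b)} For finite $\Sigma'\supset\Sigma$ we have
$\V_\Sigma(L)\subset\V_{\Sigma'}(L)$. Equality holds if all primes of
$\Sigma'\sm\Sigma$ have infinite residue degree in $L$.
\end{lemma}

\begin{proof}
(a) Passing to a projective limit, we may assume that $L'|L$ is finite, and by
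induction that $G(L'|L)=\langle\sigma\rangle$ is central of order $p$. The powers of
$\sigma-1$ then filter $\F_p[[G(L'|k)]]$ with $p$ successive quotients isomorphic to
$\F_p[[G(L|k)]]$.

(b) The inclusion is clear. If $p$ divides the residue degree of $\q$ in a Galois
extension $K'|K$, then $p$ divides the valuation at $\q$ of every norm from $K'$.
\end{proof}

\begin{proposition}\label{local}
Let $(\Omega_\p)_{\p\in\Sigma}$ be a family of local Galois $p$-extensions, and let
$\tilde k$ be the largest subextension of $k_\Sigma(p)|k$ whose completions lie in the
$\Omega_\p$. Assume that $\tilde k$ contains an infinite Galois extension $L|k$ with
$\V_\Sigma(L)=0$. Then $\tilde k_\p=\Omega_\p$ for all $\p\in\Sigma$, and the natural
maps
\begin{gather}
H^i(G_\Sigma(\tilde k))\lang\ressum_{\p\in\Sigma(\tilde k)}H^i(\tilde k_\p),
\quad i\geq1,\label{res}\\
\freeprod_{\p\in\Sigma(\tilde k)}G(k_\p(p)|\Omega_\p)\lang G(k_\Sigma(p)|\tilde k)
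\label{free}
\end{gather}
are isomorphisms.
\end{proposition}

\begin{proof}
We have $\V_\Sigma(\tilde k)=0$ by Lemma~\ref{mono}, and $\varprojlim\mu_p(K)=0$ over
the finite subextensions because $\tilde k|k$ is infinite. The limit of \eqref{PT}
shows that \eqref{res} is bijective for $i\geq2$ and surjective for $i=1$. A nonzero
element of the kernel for $i=1$ would define a proper extension of $\tilde k$ in
$k_\Sigma(p)$ with the same completions at $\Sigma$. This contradicts the maximality of
$\tilde k$.

Suppose $\tilde k_\p\neq\Omega_\p$. A nonzero character of $G(\Omega_\p|\tilde k_\p)$
extends to $G(\Omega_\p|K_\p)$ for some finite $K\subset\tilde k$. Taking the zero
character at the other places of $\Sigma(K)$, we get a nonzero element on the right of
\eqref{res} for $i=1$. Its preimage defines a proper extension of $\tilde k$ whose
completions still lie in the prescribed fields. This is again a contradiction.

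By \cite{NSW}, 4.3.14, the cohomology of the free product is
$\bigoplus'H^i(G(k_\p(p)|\Omega_\p))$ for $i\geq1$. Since
$H^2(G(k_\Sigma(p)|\tilde k))$ injects into $H^2(G_\Sigma(\tilde k))$, \eqref{res}
shows that \eqref{free} is bijective on $H^1$ and injective on $H^2$. So it is an
isomorphism (\cite{NSW}, 1.6.15).
\end{proof}

\section{Calculations of Hilbert series}

All algebras in this section are graded $\F_p$-algebras generated by finitely many
elements of degree one. We write $h_A=\sum\dim A_n\,t^n$ for the Hilbert series, $\Ten$
for tensor algebras, $[x,y]=xy-yx$, and
\[
E=\F_p[x,y]/(x^p,y^p).
\]

\begin{proposition}\label{model}
Let $\delta,\eta\in\{0,1\}$, where $\eta=1$ is allowed only if $p=2$ and $\delta=1$. For
arbitrarily large $m$ there are an $\F_p$-vector space $W$ and vectors $x_i,y_i\in W$,
$1\leq i\leq N$, with the following properties, in which
\[
A=\Ten(W)\big/\big(x_i^p,\ y_i^p,\ [x_i,y_i]:1\leq i\leq N\big).
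\]
\begin{itemize}
\item[\rm(a)] The $x_i$ span $W$, and $\dim W=N-m$.
\item[\rm(b)] If $\delta=1$, then $\sum_i([x_i,y_i]+\epsilon_ix_i^2)=0$ in $W\otimes W$
for some $\epsilon\in\F_p^N$ which is nonzero exactly when $\eta=1$.
\item[\rm(c)] Each map $E\to A$, $(x,y)\mapsto(x_i,y_i)$, is injective. There are two
elements of $W$ which generate a free subalgebra of rank two in $A$.
\item[\rm(d)] $1/h_A=N/h_E+1-N+(N+m)t-\delta t^2$.
\end{itemize}
\end{proposition}

Later $x_i$ and $y_i$ will be an inertia element and a Frobenius element. Condition (b)
is then imposed by the reciprocity law.

We need two standard facts. The algebras below are Hopf algebras whose elements of
degree one are primitive (double the degrees to avoid signs). Such an algebra is free,
on either side, over any subalgebra generated in degree one (\cite{MM}, Theorem~4.4),
with a homogeneous basis containing~$1$. Secondly, let $C$ be such a subalgebra of both
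$B$ and $B'$. Filter the amalgamated product $B*_CB'$ by word length. Then the graded
piece of length $0$ is $C$, and that of length $r\geq1$ is the direct sum of the two
alternating $r$-fold tensor products of $B/C$ and $B'/C$ over $C$ (see \cite{Co}). In
particular, both factors embed, and
\begin{equation}\label{amalgam}
1/h_{B*_CB'}=1/h_B+1/h_{B'}-1/h_C.
\end{equation}
We shall obtain $A$ by doubling a free product of copies of $E$ twice. The input is a
configuration of planes.

\begin{lemma}\label{planes}
For $g\geq5$ there are a vector space $Q$ of dimension at most $5g$ and planes
$P_j\subset Q$ with bases $(x_j,y_j)$, $1\leq j\leq n$, such that $n\geq g^2/2$, the
$x_j$ span $Q$, and the kernel of
\[
\bigoplus_jP_j\otimes P_j\lang Q\otimes Q
\]
has dimension $\delta$. For $\delta=1$ it is spanned by
$\omega=([x_j,y_j]+\epsilon_jx_j^2)_j$, where $\epsilon$ has exactly $3\eta$ nonzero
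entries.
\end{lemma}

\begin{proof}
Start with independent vectors $b_1,\dots,b_g,c_1,\dots,c_g$ and put $b_0=c_0=0$. For
$0\leq r<s\leq g$ take the pair
\begin{equation}\label{first}
(b_r-b_s,\ c_r-c_s)\ \text{ if } s>r+1,\qquad (c_r-c_s,\ b_s-b_r)\ \text{ if } s=r+1.
\end{equation}
The first entries span all $b_r$ and $c_r$. The planes have the form
$v_{rs}\otimes\F_p^2\subset\F_p^g\otimes\F_p^2$, and the tensors $v_{rs}\otimes v_{rs}$
are symmetric and linearly independent. This settles the case $\delta=0$.

Let $\delta=1$. Put $\epsilon=\eta$ for $(r,s)=(0,2),(0,4),(2,4)$, and $\epsilon=0$ for
all other pairs, including those added below. Summing over \eqref{first}, we find
\[
\sum([x,y]+\epsilon x^2)=\sum_{r=1}^g[b_r,w_r],
\]
where $w_r=gc_r-\sum_{s\neq r}c_s$, except that $\eta b_4$ is added to $w_2$.

Consider five independent vectors $z_i$, $i\in\Z/5\Z$, and put $z_i'=z_{i-1}+z_{i+1}$.
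The only relations between the five spaces $\langle z_i,z_i'\rangle^{\otimes2}$ are the
multiples of $\sum[z_i,z_i']=0$. Indeed, suppose
$\sum(\alpha_iz_iz_i+\beta_iz_iz_i'+\gamma_iz_i'z_i+\kappa_iz_i'z_i')=0$. The coefficient
of $z_{i-1}z_{i+1}$ gives $\kappa_i=0$, that of $z_iz_i$ gives $\alpha_i=0$, and those of
$z_iz_{i\pm1}$ give $\beta_i=-\gamma_{i\pm1}$. As $5$ is odd, the $\gamma_i$ are equal.

For each $r=1,\dots,g$ adjoin three new basis vectors $z_1,z_2,z_3$, put $z_0=b_r$ and
$z_4=w_r-z_1$, and add the four pairs $(z_i,z_i')$ with $i\neq0$. The omitted pair is
$(b_r,w_r)$, so the four commutators have sum $-[b_r,w_r]$. Hence $\omega$ lies in the
kernel. The first entries still span.

Now take any element of the kernel. The three vectors adjoined for $r$ occur in only
four planes. So the sum of the corresponding four components lies in
$\langle b_r,w_r\rangle^{\otimes2}$, and these components are $\lambda_r[z_i,z_i']$ for
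some $\lambda_r\in\F_p$. The components belonging to \eqref{first} therefore have sum
$\sum\lambda_r[b_r,w_r]$. In any such sum the coefficient of $b_rc_s$ is symmetric in
$r$ and $s$, so all $\lambda_r$ are equal. After subtracting a multiple of $\omega$,
only components from \eqref{first} remain, and they vanish by the case $\delta=0$.
\end{proof}

Let $E_j\cong E$ be the algebra with degree one part $P_j$, and put
\[
B=E_1*\cdots*E_n,\qquad U=\ker\big(B_1=\textstyle\bigoplus P_j\to Q\big),\qquad
F=\Ten(U).
\]
Fix a splitting $B_1=U\oplus Q$. If $\delta=1$, we regard $\omega$ as an element of
$B_1\otimes B_1$. It maps to zero in $B$, and its component in $Q\otimes Q$ is zero. Let
$\omega'$ be its component in $(U\otimes Q)\oplus(Q\otimes U)$, and $\omega''$ its
component in $U\otimes Q$. The latter is the image of $\omega$ in $B_1\otimes Q$, so it
is nonzero. If $\delta=0$, put $\omega'=\omega''=0$.

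\begin{lemma}\label{bimodule}
The map $F\to B$ is injective. The bimodule
$\mathcal B=(F\otimes Q\otimes F)/F\omega'F$ is free as a right $F$-module, and the
natural map $\mathcal B\to B/F$ is injective.
\end{lemma}

\begin{proof}
The augmentation ideal of $B$ is $\bigoplus_jBP_j$. Since $B$ is free over $E_j$,
\begin{equation}\label{kernel}
\ker(B\otimes P_j\to BP_j)\subset BP_j\otimes P_j.
\end{equation}
We show by induction on $r$ that $U^{\otimes r}\to B/BP_j$ is injective for every $j$.
This is clear for $r=0$. If it holds for $r$, then \eqref{kernel} shows that
\begin{equation}\label{inj}
U^{\otimes r}\otimes P_i\lang BP_i\quad\text{is injective for every } i.
\end{equation}
So an element of $U^{\otimes r}\otimes U\subset\bigoplus_iU^{\otimes r}\otimes P_i$ with
image in $BP_j$ lies in $U^{\otimes r}\otimes(U\cap P_j)=0$. This completes the
induction and proves the first assertion.

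Next we prove that
\begin{equation}\label{reduced}
\mathcal B\otimes_F\F_p=(F\otimes Q)/F\omega''\lang B/(F+BU)=(B/F)\otimes_F\F_p
\end{equation}
is injective. Let $\phi\in U^{\otimes r}\otimes Q$ have image in $BU$. After subtracting
an element of $B\otimes U$ we get an element of $\ker(B\otimes B_1\to B)$. Project it
back to $B\otimes Q$. By \eqref{kernel} we obtain
\[
\phi\in\bigoplus_jBP_j\otimes P_j\subset B\otimes Q.
\]
For $r=0$ this forces $\phi=0$. For $r\geq1$, \eqref{inj} shows that
\[
\phi\in U^{\otimes(r-1)}\otimes\bigoplus_j(P_j\otimes P_j)\subset
U^{\otimes(r-1)}\otimes B_1\otimes Q.
\]
Since $\phi\in U^{\otimes r}\otimes Q$, its image in
$U^{\otimes(r-1)}\otimes Q\otimes Q$ is zero. Lemma~\ref{planes} now gives
$\phi\in U^{\otimes(r-1)}\omega''$, as required.

By the injectivity of \eqref{reduced}, a minimal homogeneous generating system of the
right module $\mathcal B$ maps to part of a basis of the free right module $B/F$. The
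remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
Let $B'=B*_FB$, with the two embeddings $\iota_1,\iota_2$. Their difference is a map of
$F$-bimodules $d=\iota_2-\iota_1:B/F\to B'$. It induces an injection
$\Ten_F(B/F)\to B'$ (compare the description of $B*B$ by differential forms in
\cite{CQ}). Indeed, $da_1\cdots da_r$ has length at most $r$, and each of its two
components of length $r$ is $\pm a_1\otimes\cdots\otimes a_r$. As $\mathcal B$ is right
free and $B/F$ is left free, Lemma~\ref{bimodule} shows that $\Ten_F(\mathcal B)$
injects into $\Ten_F(B/F)$. Therefore
\[
C:=\Ten_F(\mathcal B)=\Ten(U\oplus Q)/(\omega')
\]
is the subalgebra of $B'$ generated by $U\oplus dQ$. Put $q=\dim Q$, so that
$\dim U=2n-q$. A basis of the right module $\mathcal B$ has generating series
$(qt-\delta t^2)h_F$, by the left side of \eqref{reduced}. Hence
\[
1/h_C=1/h_F-qt+\delta t^2=1-2nt+\delta t^2.
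\]

Choose a set $J$ of at most $5g+3$ indices such that the $x_j$, $j\in J$, span $Q$ and,
if $\delta=1$, $J$ contains the support of $\epsilon$. In the $2n$ planes
$\iota_1P_j$, $\iota_2P_j$ of $B'_1$ we use the bases
\begin{equation}\label{bases}
(\iota_1x_j,-\iota_1y_j)\ \text{ for all } j,\quad
(\iota_2x_j,\iota_2y_j)\ \text{ for } j\in J,\quad
(\iota_2y_j,-\iota_2x_j)\ \text{ for } j\notin J.
\end{equation}
If $\delta=1$, each pair inherits the coefficient $\epsilon_j$, and the sum of the
expressions $[x,y]+\epsilon x^2$ over \eqref{bases} is
$\iota_2\omega-\iota_1\omega=\omega'\in(U\oplus dQ)^{\otimes2}$. (Recall that $p=2$ if
$\epsilon\neq0$.)

The first entries of \eqref{bases} span $\iota_1Z\oplus dQ$, where $Z\subset B_1$ is
spanned by all $x_j$ and by the $y_j$ with $j\notin J$. We have $Z+U=B_1$, and
$U'=Z\cap U$ has codimension $\#J$ in $U$. The tensor $\omega'$ involves only a subspace
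$U_0\subset U$ of dimension at most $10g$, while $\dim U\geq g^2-5g$. For large $g$
there is therefore an automorphism $\theta$ of $U$ with
\[
\theta|_{U_0}=\mathrm{id},\qquad U'+\theta U'=U.
\]
Namely, take a basis $(u_a)$ of a complement of $U'$, and equally many $u_a'\in U'$
which are independent modulo $U_0+\sum\F_pu_a$. Let $\theta u_a'=u_a'+u_a$, and let
$\theta$ fix a complement of $\sum\F_pu_a'$ that contains $U_0$ and the $u_a$. Together
with the identity of $Q$, $\theta$ fixes $\omega'$ and so defines an automorphism
of~$C$.

Let $A=B'*_CB'$, where the embedding into the second factor is twisted by $\theta$. Put
$W=A_1$ and $N=4n$. As the $N$ pairs we take \eqref{bases} in the first factor, and
\eqref{bases} with the second entries negated in the second factor. Both amalgamations
only identify elements of degree one, so $A$ has the stated presentation. Assertion (c)
holds because all copies of $B$ embed and $B\supset F$. Assertion (b) holds because the
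two factors contribute $\omega'$ and $-\omega'$. The span of the first entries contains
$U'+\theta^{-1}U'=U$, hence the degree one parts of both factors. Finally,
\eqref{amalgam} gives $1/h_B=n/h_E+1-n$ and
\[
\frac1{h_A}=\frac4{h_B}-\frac2{h_F}-\frac1{h_C}
=\frac N{h_E}+1-N+(6n-2q)t-\delta t^2.
\]
Since $\dim W=2n+2q$, we obtain (a) and (d) with $m=2n-2q\geq g^2-10g$.
\end{proof}

\section{Choice of the auxiliary primes}\label{primesec}

\begin{definition}
A set $\cP$ of tame primes is \emph{ample} if, for every finite Galois extension $K|k$
containing $\mu_p$ and every $\sigma\in G(K|k(\mu_p))$, infinitely many primes of $\cP$
have Frobenius conjugate to $\sigma$.
\end{definition}

By Chebotarev's theorem, the tame primes outside a set of density zero form an ample
set.

Put $\eta=1$ if $-1\notin k^{\times p}$ and $\eta=0$ otherwise. In this section and the
next, $T$ is a finite nonempty set of places such that
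\begin{equation}\label{large}
T\supset S_p\cup S_\infty,\qquad \Cl_T(k)/p=0,\qquad \#T-1+\delta=m,
\end{equation}
where $m$, $W$, $x_i$, $y_i$ are as in Proposition~\ref{model}. Any finite set of places
is contained in such a set, because $m$ can be taken arbitrarily large. The space
$V=\mathcal O_{k,T}^\times/p$ has dimension $m$.

\begin{proposition}\label{primes}
Every ample set $\cP$ contains a set $S_0=\{\q_1,\dots,\q_N\}$ of $N$ primes outside $T$
for which there is a surjection $W\to G(k_{S_0}^{T,\el}|k)$ with the following property.
For each $i$, the reciprocity map sends a basis of $k_{\q_i}^\times/p$ to the images of
$x_i$ and $y_i$.
\end{proposition}

\begin{proof}
Let $\cR$ be the kernel of $\F_p^N\to W$, $(a_i)\mapsto\sum a_ix_i$. It has dimension
$m$. If $\eta=1$, applying $\alpha\otimes\alpha$ to \ref{model}(b) for all
$\alpha\in W^\vee$ shows that $\epsilon\in\cR$. So we can choose an isomorphism
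$e=(e_1,\dots,e_N):V\to\cR$ which satisfies $e(-1)=\epsilon$ in case $\delta=1$. We also
choose a matrix $\ell$ with $\sum_j\ell_{ij}x_j=y_i$ for all $i$.

We shall find primes $\q_j$, isomorphisms $\lambda_j:U_{\q_j}/p\to\F_p$ on the local
units, and elements $s_j\in k^\times/p$ of valuation $1$ at $\q_j$ and $0$ at all other
primes outside $T$, such that
\begin{equation}\label{symbols}
\lambda_j|_V=e_j,\qquad \lambda_j(s_i)=\ell_{ij}\quad(i\neq j).
\end{equation}
This suffices. Indeed, let $\tau_j\in G(k_{S_0}^{T,\el}|k)$ be the image of
$\lambda_j^{-1}(1)$. The $\tau_j$ generate this group because $\Cl_T(k)/p=0$.
Reciprocity for $u\in V$ gives $\sum e_j(u)\tau_j=0$, so $x_j\mapsto\tau_j$ is well
defined on $W$. Reciprocity for $s_i$ shows that $s_i\in k_{\q_i}^\times/p$ maps to
$-\sum_{j\neq i}\ell_{ij}\tau_j$, which is the image of $\ell_{ii}x_i-y_i$.

The primes are chosen one after another. Put $T_j=T\cup\{\q_1,\dots,\q_{j-1}\}$. By
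class field theory, prescribing the Frobenius of $\q_j$ in $k_{T_j}^\el|k$ ensures that
there is an $s_j$ with any given image in $\prod_{\p\in T_j}k_\p^\times/p$. We always
require $s_j$ to be a unit at $\q_i$ with $\lambda_i(s_j)=\ell_{ji}$ for $i<j$. It
remains to arrange the values of $\lambda_j$ on
$V_j=V\oplus\langle s_1,\dots,s_{j-1}\rangle$. Fix an isomorphism of groups
$\mu_p\cong\F_p$.

Suppose $\delta=0$. The extension $k(\mu_p,\sqrt[p]{V_j})|k$ has group
$\Hom(V_j,\mu_p)\rtimes G(k(\mu_p)|k)$, which has no quotient of order $p$. So it is
linearly disjoint from $k_{T_j}^\el$. We may therefore prescribe in addition that a
Frobenius above $\q_j$ be a given element of $\Hom(V_j,\mu_p)$, and take for $\lambda_j$
the corresponding power residue symbol.

Suppose $\delta=1$. Let $\langle\ ,\ \rangle$ be the sum of the Hilbert symbols on
$\prod_{\p\in T}k_\p^\times/p$, a perfect skew-symmetric pairing. The space $V$ injects
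into this product, since an element of the kernel defines an unramified extension in
which $T$ splits. Hence there is a linear map $w$ from $V^\vee$ to the product with
$\langle u,w(f)\rangle=-f(u)$ for $u\in V$. Put $w_j=w(e_j)$. Then
\[
\sum_jw_j\otimes x_j=0,\qquad\langle w_j,w_j\rangle=\langle-1,w_j\rangle=-\epsilon_j.
\]
Define an alternating matrix by $c_{ii}=0$ and $c_{ij}=-\langle w_i,w_j\rangle$ for
$i\neq j$. By \ref{model}(b),
\[
\sum_{i,j}c_{ij}x_ix_j=-\sum_i\epsilon_ix_i^2=\sum_i[x_i,y_i]
=\sum_{i,j}(\ell_{ij}-\ell_{ji})x_ix_j .
\]
Thus $c-(\ell-\ell^t)$ lies in the kernel $\F_p^N\wedge\cR$ of
$\bigwedge^2\F_p^N\to\bigwedge^2W$. Changing $\ell$ by an element of $\F_p^N\otimes\cR$
before any prime is chosen, we may assume that $\ell-\ell^t=c$. Now we require that
$s_j$ have image $w_j$ at $T$, and we put $\lambda_j(u)=(u,s_j)_{\q_j}$. The product
formula gives, for $u\in V$ and $i<j$,
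\[
\lambda_j(u)=-\langle u,w_j\rangle=e_j(u),\qquad
\lambda_j(s_i)=\lambda_i(s_j)-\langle w_i,w_j\rangle=\ell_{ji}+c_{ij}=\ell_{ij}.
\]
In both cases \eqref{symbols} holds, and each $\q_j$ can be taken in $\cP\sm T_j$.
\end{proof}

\section{An extension with finite local degrees}

Let $T$ satisfy \eqref{large}, let $S_0$ be as in Proposition~\ref{primes}, and put
$\Sigma=T\cup S_0$. Let $L$ be the largest subextension of $k_{S_0}^T(p)|k$ whose
completions above each $\q_i$ lie in $k_{\q_i}^\el$. We write
\[
G=G(L|k),\qquad\Lambda=\F_p[[G]],\qquad
D_i=G(k_{\q_i}^\el|k_{\q_i})\cong(\Z/p\Z)^2,
\]
and $I$ for the augmentation ideal of $\Lambda$. Then $I/I^2=G(k_{S_0}^{T,\el}|k)$. A
choice of prolongations gives homomorphisms $D_i\to G$, and the graded algebra of
$\F_p[D_i]$ is $E$. So Proposition~\ref{primes} provides a surjection
\[
\pi:A\lang\gr\Lambda=\bigoplus_nI^n/I^{n+1}
\]
whose restriction to the $i$-th copy of $E$ is induced by $D_i\to G$.

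\begin{theorem}\label{aux}
The map $\pi$ is an isomorphism; in particular, $L|k$ is infinite and the $D_i$ inject
into $G^{\mathit{ab}}/p$. Moreover, $\V_\Sigma(L)=0$, and $H^1(G_\Sigma(k),\mu_p)$
injects into $\bigoplus_iH^1(k_{\q_i},\mu_p)$.
\end{theorem}

\begin{proof}
For $n\geq1$ let $M_n=(\Lambda/I^n)^\vee$, with Cartier dual
$M_n'=\Lambda/I^n\otimes\mu_p$. Let $H^1_\cL(M_n)\subset H^1(G_\Sigma(k),M_n)$ be the
Selmer group for the local conditions
\[
\cL_\p=0\quad(\p\in T),\qquad\cL_{\q_i}=H^1(D_i,M_n),
\]
and let $H^1_{\cL^\perp}(M_n')\subset H^1(G_\Sigma(k),M_n')$ be the Selmer group for
their orthogonal complements. Write $h^j$ for $\dim H^j$. The Greenberg--Wiles formula
(\cite{NSW}, 8.7.9) reads
\begin{equation}\label{GW}
h^1_\cL(M_n)-h^1_{\cL^\perp}(M_n')=h^0(k,M_n)-h^0(k,M_n')
+\sum_{\p\in\Sigma}\big(\dim\cL_\p-h^0(k_\p,M_n)\big).
\end{equation}
A cocycle whose class lies in $H^1_\cL(M_n)$ defines a homomorphism
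$G_\Sigma(k)\to M_n\rtimes G$. The fixed field of its kernel satisfies the conditions
defining $L$, so the cocycle factors through $G$. Since
$H_1(G,\Lambda/I^n)=I^n/I^{n+1}$, we get
\begin{equation}\label{upper}
h^1_\cL(M_n)\leq\dim I^n/I^{n+1}\leq\dim A_n.
\end{equation}

Assume inductively that $\pi$ is bijective in degrees less than $n$. We compute the
right side of \eqref{GW}. First, $h^0(k,M_n)=1$. By \ref{model}(c), $A$ is free over a
polynomial ring generated by an element of $W$, and this element is not a zero divisor.
So the $G$-invariants of $\Lambda/I^n$ are $I^{n-1}/I^n$. If $\delta=0$, no composition
factor of $M_n'$ is trivial. In both cases,
\[
h^0(k,M_n')=\delta\dim A_{n-1}.
\]
Each $\p\in T$, archimedean or not, contributes $-\dim M_n=-\sum_{r<n}\dim A_r$.

For the contribution of $\q_i$, let $f$ run through a homogeneous basis of $A$ as a left
module over the $i$-th copy of $E$. Let $\mathfrak m$ be the augmentation ideal of
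$\F_p[D_i]$. Lifting each $\pi(f)$ to $I^{\deg f}$, we get a map of $D_i$-modules
\[
\bigoplus_{\deg f<n}\F_p[D_i]/\mathfrak m^{\,n-\deg f}\lang\Lambda/I^n.
\]
It is surjective because $\pi$ is, and the dimensions agree by the induction hypothesis.
So it is an isomorphism. For $r\geq1$ we have $H_1(D_i,\F_p[D_i]/\mathfrak m^r)=E_r$,
the part of degree $r$ of $E$. Hence
\[
h^1(D_i,M_n)-h^0(D_i,M_n)=\sum_{\deg f\leq n}(\dim E_{n-\deg f}-1),
\]
the terms with $\deg f=n$ being zero. This is the coefficient of $t^n$ in
$h_A-h_A/((1-t)h_E)$. Altogether, the right side of \eqref{GW} is the coefficient of
$t^n$ in
\[
\frac{h_A}{1-t}\Big(\frac1{h_A}-\delta t(1-t)-\#T\cdot t+N(1-t)-\frac N{h_E}\Big).
\]
By \ref{model}(d) and \eqref{large}, the bracket equals $1+(m-\delta-\#T)t=1-t$. Thus
\[
h^1_\cL(M_n)-h^1_{\cL^\perp}(M_n')=\dim A_n.
\]
Comparing with \eqref{upper}, we see that $\pi$ is bijective in degree $n$ and that
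$H^1_{\cL^\perp}(M_n')=0$. This completes the induction.

The vanishing of the dual Selmer groups says that the natural maps
\[
H^1(G_\Sigma(k),\Lambda/I^n\otimes\mu_p)\lang\bigoplus_iH^1(D_i,M_n)^\vee
=\bigoplus_iH_1(D_i,\Lambda/I^n)
\]
are injective. For $n=1$ this is the last assertion of the theorem. In the projective
limit we obtain an injection of $\V_\Sigma(L)$ into $\bigoplus_iH_1(D_i,\Lambda)$. This
group is zero because the $D_i$ are subgroups of $G$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Choose $T^*\supset S\cup T$ satisfying \eqref{large}. Apply Proposition~\ref{primes} and
Theorem~\ref{aux} to $T^*$ and to the set of tame primes outside $\M$. We obtain $S_0$,
$\Sigma=T^*\cup S_0$ and $L$.

Let $\Omega$ be as in the theorem. Extend it to $\Sigma$ by $\Omega_\p=k_\p$ for
$\p\in T$ and $\Omega_\p=k_\p^\nr(p)$ for $\p\in T^*\sm(S\cup T)$. Then $k_\Omega^T$ is
the field $\tilde k$ of Proposition~\ref{local}. For tame $\q$ the group
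$G(k_\q(p)|k_\q)$ has two generators, so a Galois $p$-extension of $k_\q$ which is not
procyclic contains $k_\q^\el$. Hence $L\subset k_\Omega^T$, and Proposition~\ref{local}
applies. It gives (ii) at once. Dividing \eqref{free} by the normal subgroup generated
by the factors above $\Sigma\sm(S\cup S_0)$ gives (iii).

For (iv), note that $H^i(\Omega_\p)=0$ for $i\geq1$ and $\p\in S'$, and that
$H^i_\nr(\Omega_\p)=0$ for $i\geq1$ at the non-archimedean places of
$\Sigma\sm(S'\cup T\cup T')$. So the localization maps in the sequence \eqref{exc} for
$(X\sm S',T\cup T')_{k_\Omega^T}$ are the isomorphisms \eqref{res}, and (iv) follows.

We turn to (i). Suppose that all $\Omega_\p$, $\p\in S\cup S_0$, are finite. By (ii)
they are the completions of a finite Galois subextension $K|k$ of $k_\Omega^T$. By (iv)
and the Hochschild--Serre spectral sequence,
\[
H^i(G(k_\Omega^T|K))=H^i_\et((X,S\cup S_0\cup T)_K).
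\]
By \eqref{top}, the cohomological dimension is $3$ if $\delta=1$ and at most $2$ if
$\delta=0$. The group is infinite and has finite abelianization by class field theory,
so it is not free. This proves the first part of (i).

Now let $\mathcal G=G_{S\cup S_0}^T(k)(p)$. By (iv), its cohomology is that of
$(X\sm(S\cup S_0),T)$. The last assertion of Theorem~\ref{aux} and \eqref{PT} show that
$H^1(G_\Sigma(k))\to\bigoplus_{T^*}H^1(k_\p)$ is surjective and that
$H^2(G_\Sigma(k))\to\bigoplus_\Sigma H^2(k_\p)$ is injective. With \eqref{exc} we get
\[
H^1(\mathcal G)\twoheadrightarrow\bigoplus_{\p\in S}H^1(k_\p),\qquad
H^2(\mathcal G)\hookrightarrow\bigoplus_{\p\in S\cup S_0}H^2(k_\p).
\]
The local cup-products are surjective. So it is enough to span the space of those
classes in $H^2(\mathcal G)$ which vanish at $S$. By \eqref{PT}, its dimension is at most
$N-\delta$. It contains the cup-products of the classes in $W^\vee=H^1(G(L|k))$.

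The dual of $W^\vee\otimes W^\vee\to\bigoplus_iH^2(k_{\q_i})$ sends the $i$-th basis
vector to a nonzero skew-symmetric tensor $\rho_i\in\langle x_i,y_i\rangle^{\otimes2}$.
Such a tensor is a quadratic relation of the $i$-th copy of $E$, also for $p=2$. The
space of quadratic relations of an algebra has as its dimension the coefficient of $t^2$
in $1/h$. So \ref{model}(d) shows that the map from the direct sum of the quadratic
relation spaces of the $N$ copies of $E$ onto that of $A$ has a kernel of dimension
$\delta$. Hence the $\rho_i$ span a space of dimension at least $N-\delta$. This proves
the assertion on cup-products, and also $H^2(\mathcal G)\neq0$. The assertion on the
cohomological dimension follows from \eqref{top}. \qed

\begin{example}\label{sharp}
Let $k=\Q$, $p$ odd, $S=T=\varnothing$, and let $S_0=\{q_1,\dots,q_N\}$ be any nonempty
set of tame primes. Let $\chi_i$ be an $\F_p$-valued character of conductor $q_i$, and
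$\nu_i$ the unramified local character at $q_i$ with value $1$ on the Frobenius. For
$t\in\F_p^N$, the local character $\chi_i+t_i\nu_i$ defines a ramified extension
$\Omega_{q_i}$ of degree $p$. The character $\sum a_j\chi_j$ factors through
$G(\Q_\Omega^\varnothing|\Q)$ if and only if
\[
t_ia_i=\sum_{j\neq i}a_j\chi_j(\mathit{Frob}_{q_i})\quad\text{for all } i.
\]
The determinant of this system has degree one in each $t_i$ and contains the monomial
$t_1\cdots t_N$. So it is nonzero for some $t\in\F_p^N$. For this choice
$\Q_\Omega^\varnothing=\Q$, and assertion (ii) fails.
\end{example}

\section{Adding further ramified primes}\label{addsec}

From now on $k$ is a number field. Fix a finite set
$\Sigma_0\supset S\cup T\cup S_p\cup S_\infty$. The letter $R$ denotes a finite set of
tame primes outside $\Sigma_0$. Let $L_R$ be the largest subextension of
$k_R^{\Sigma_0}(p)|k$ with all ramification indices at most $p$. Let $Z(R)$ be the set
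of primes outside $\Sigma_0$ with finite residue degree in $L_R$. It shrinks as $R$
grows.

\begin{definition}
We call $R$ \emph{good} if $L_R|k$ is infinite and $\V_{\Sigma_0\cup R}(L_R)=0$.
\end{definition}

\begin{lemma}\label{good}
{\rm(a)} If $R$ is good and $\q\notin\Sigma_0\cup Z(R)$ is tame, then $R\cup\{\q\}$ is
good.

{\rm(b)} Let $K|k$ be a finite Galois $p$-extension, not necessarily abelian, and let
$R(K)$ be the set of primes outside $\Sigma_0$ which ramify in $K$. If $R(K)$ is good,
then assertions {\rm(i)--(iv)} of Theorem~\ref{almostall} hold for $K$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{mono}. For (b), put $\Sigma=\Sigma_0\cup R(K)$. Let
$\Omega_\p$ be $k_\p(p)$ for $\p\in S$, $K_\p$ for $\p\in T$, and $K_\p^\nr(p)$ for the
other $\p\in\Sigma$. The field $\tilde k$ of Proposition~\ref{local} is then $K_S^T(p)$.
It contains $L_{R(K)}$ by Abhyankar's lemma. As in the previous section, the proposition
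and \eqref{exc} give (i) and (iii). Using $(\varnothing,S\cup T)$ in place of $(S,T)$,
we get (ii) from \eqref{free}. Using $(\varnothing,T)$, we get (iv) from \eqref{top} and
the finiteness of the class group.
\end{proof}

The estimate in the next proof follows the method of Serre \cite{Se}.

\begin{proposition}\label{thin}
Let $\cP$ be ample and let $Y$ be a finite set of primes outside $\Sigma_0$. Then $\cP$
contains a good set $R$ with
\[
Z(R)\cap Y=\varnothing\quad\text{and}\quad\sum_{\q\in Z(R)}|\q|^{-1}<\infty.
\]
\end{proposition}

\begin{proof}
Choose $T^*\supset\Sigma_0\cup Y$ satisfying \eqref{large}. Let $R=S_0\subset\cP$,
$\Sigma$, $L$ and $G$ be as in Theorem~\ref{aux} for $T^*$. Since $L\subset L_R$,
Lemma~\ref{mono} shows that $R$ is good. Proposition~\ref{local} applies to
$\tilde k=L_R$, with $\Omega_\p=k_\p^\nr(p)$ on $T^*\sm\Sigma_0$. Hence
$Z(R)\cap Y=\varnothing$.

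We claim that $G$ has only finitely many conjugacy classes of torsion elements. By
Proposition~\ref{local} and \eqref{exc}, $(X,\Sigma)_L$ has no cohomology in positive
degrees. Suppose that $\sigma\in G$ has order $p$ and lies in no conjugate of any $D_i$.
Then $(X,\Sigma)_L$ is an \'etale covering of $(X,\Sigma)_{L^\sigma}$. Passing to the
limit in \eqref{top}, we get
\[
H^4(\langle\sigma\rangle)=H^4_\et((X,\Sigma)_{L^\sigma})=0,
\]
which is absurd. So every element of order $p$ is conjugate into some $D_i$. Such an
element is nonzero in $G^{\mathit{ab}}/p$, hence there is no element of order $p^2$.
This proves the claim. The Frobenius of each prime of $Z(R)\sm\Sigma$ lies in one of
these classes.

Let $G_n=G\cap(1+I^n)$ be the Zassenhaus filtration and $d=\dim W$. The order of
$G/G_{n+1}$ is at most $\#\Lambda/I^{n+1}\leq p^{d^{n+1}}$. Its central subgroup
$G_n/G_{n+1}\subset A_n$ contains all iterated commutators of $n$ elements of $W$. By
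\ref{model}(c) and Witt's formula, its dimension is at least $n^2$ for large $n$. So
each conjugacy class of $G/G_{n+1}$ has proportion at most $p^{-n^2}$.

Let $\nu$ be the absolute degree and $\Delta$ the absolute value of the discriminant of
the fixed field of $G_{n+1}$. The ramification over $k$ is tame and confined to $R$, so
$\log\Delta\ll\nu$. By \cite{LO}, Theorem~1.3, if $\log x\geq10\nu(\log\Delta)^2$, then
the number of primes of norm at most $x$ with Frobenius in a class of proportion $\rho$
is at most
\[
2\rho\,\mathrm{Li}(x)+c_1x\exp\big(-c_2\sqrt{(\log x)/\nu}\,\big),
\]
with absolute constants $c_1,c_2>0$. Take
$n=\lfloor\log\log\log x/(2\log d)\rfloor$. Then $\nu=(\log x)^{o(1)}$, and
$p^{n^2}\geq(\log\log x)^2$ for large $x$. Therefore
\[
\#\{\q\in Z(R):|\q|\leq x\}\ll\frac x{\log x\,(\log\log x)^2},
\]
and the convergence follows by partial summation.
\end{proof}

\section{Proof of Theorem~\ref{almostall}}

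We count surjections $\chi:G_k\to\Gamma$; each field arises from the same number of
them. We use two results of Wood (\cite{Wo}, \S\S2,\,3). First, the number of $\chi$
with conductor of norm at most $x$ is asymptotic to $cx(\log x)^{w-1}$, where $c>0$ and
\[
w=\sum_{1\neq\gamma\in\Gamma}[k(\mu_{\mathrm{ord}(\gamma)}):k]^{-1}\geq1.
\]
Secondly, outside a fixed finite set of places, which we include in $\Sigma_0$, the
local components of $\chi$ at any finitely many primes are asymptotically independent,
and the probability of a local character is proportional to the inverse of the norm of
its conductor. So a tame prime $\q\notin\Sigma_0$ ramifies with probability
$a_\q/(|\q|+a_\q)$, where $a_\q=\#\Hom(U_\q,\Gamma)-1\geq1$. Let $\mathbf R$ be a random
set of tame primes outside $\Sigma_0$, containing each $\q$ independently with this
probability. A condition on $R(K)$ which involves only finitely many primes has a
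density, equal to its probability for $\mathbf R$.

We also need a bound for large primes. The number of $\chi$ with $R(K)=R$ is
$\ll\prod_{\q\in R}a_\q$, since $\Hom(G_{\Sigma_0}(k),\Gamma)$ is finite. By
Chebotarev's theorem, $\sum_{|\q|\leq y}a_\q/|\q|=w\log\log y+O(1)$. The standard bound
for sums of non-negative multiplicative functions (\cite{HT}, Theorem~01) gives
\[
\sum_{R:\ \prod_{\q\in R}|\q|\leq y}\ \prod_{\q\in R}a_\q\ \ll\
\frac y{\log2y}\prod_{|\q|\leq y}\Big(1+\frac{a_\q}{|\q|}\Big)\ \ll\ y(\log2y)^{w-1}
\]
for $y\geq1$. Take $y=x/|\q|$ and use $w\geq1$. Among the $\chi$ with conductor of norm
at most $x$, the proportion ramified at $\q$ is then at most $c'/|\q|$, with $c'$
independent of $x$ and $\q$.

Let $\varepsilon>0$. Ampleness consists of countably many conditions. So, by the
Borel--Cantelli lemma, $\mathbf R\sm Z$ is almost surely ample for any fixed set $Z$ with
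$\sum_Z|\q|^{-1}<\infty$. By Proposition~\ref{thin}, there are thus finitely many good
sets $R_1,\dots,R_a$ such that $\mathbf R$ contains one of them with probability at
least $1-\varepsilon$, and such that $\sum_Z|\q|^{-1}$ converges for
$Z=\bigcup_iZ(R_i)$. Choose a finite set $Y\subset Z$ with
$c'\sum_{Z\sm Y}|\q|^{-1}<\varepsilon$. Now apply the proposition to $\mathbf R\sm Z$ and
$Y$. We find finitely many sets $R_1',\dots,R_b'$, disjoint from $Z$ and with
$Z(R_j')\cap Y=\varnothing$, such that $\mathbf R$ contains one of them with probability
at least $1-\varepsilon$. Hence the fields $K$ with
\[
R(K)\supset R_i\cup R_j'\ \text{ for some } i,j,\qquad R(K)\cap Z\subset Y
\]
have lower density at least $1-3\varepsilon$.

For such a field, start with the good set $R_i$. By Lemma~\ref{good}(a), it stays good
when the primes of $R(K)\sm Z$ are added. The resulting set contains $R_j'$, so the
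remaining primes of $R(K)$, which lie in $Y$, can be added as well. Thus $R(K)$ is good,
and Lemma~\ref{good}(b) applies. As $\varepsilon$ was arbitrary, the theorem
follows. \qed

\end{document}
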